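# Three colours suffice for 4-regular graphs of large girth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph of maximum degree 4 and sufficiently large girth is 3-colourable. This proves a conjecture of Wormald and settles the last open case of Grünbaum's 1970 girth problem. More generally, for every $q\ge3$, graphs of maximum degree at most $q\ln q+1$ and large girth are $q$-colourable, even from lists. We also show that the Bernoulli shifts of the free groups $\mathbb F_2$ and $\mathbb F_3$ have measurable chromatic numbers 3 and 4, and that cubic graphs of large girth have circular chromatic number at most $3-\varepsilon$. The main tool is a transfer principle that turns local algorithms with few probes into exact solutions on every regular graph of large girth.

## 1. Introduction

### Previous results

Grünbaum [11] conjectured that for every $k$ there are $k$-regular $k$-chromatic graphs of arbitrarily large girth. This is true for $k=3$. Borodin and Kostochka, Catlin, and Lawrence disproved it for $k\ge7$ (see [14]). Kostochka [16] proved that maximum degree $\Delta$ and large girth imply $\chi\le\lfloor\Delta/2\rfloor+2$, which leaves only $k=4$. The bound $(1+o(1))\Delta/\ln\Delta$ of Kim [15], extended by Molloy [18] and Bernshteyn [4], concerns large $\Delta$.

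Random 4-regular graphs are 3-colourable with high probability, by work of Achlioptas and Moore [1] and Shi and Wormald [20] on greedy algorithms. Hoppen and Wormald [14] showed how to transfer many greedy algorithms from random regular graphs to all regular graphs of large girth. Their transfer leaves a small positive density of errors, so it does not apply to the chromatic number. They note this limitation and state Wormald's conjecture that 4-regular graphs of large girth are 3-colourable.

The same obstacle appears on the $d$-regular tree $T_d$. Lyons and Nazarov [17] asked how many colours a factor of iid proper colouring needs. For the Bernoulli shift of $\mathbb F_2$, the answer was known to be 3 or 4 [8]. Thornton [22], with computer assistance, constructed a factor of iid 3-colouring of all but an arbitrarily small density of $T_4$, and a proper 5-colouring of $T_6$.

Finally, Nešetřil's Pentagon conjecture says that cubic graphs of large girth have circular chromatic number $\chi_c\le5/2$. The best upper bound I know of is the value 3 given by Brooks' theorem (see [9]). Hatami [12, Question 3.3] asked whether $\chi_c<3$.

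### New results

In a *correspondence (DP) $q$-colouring problem*, each vertex has a palette of $q$ colours, and each edge carries a bijection between the palettes of its ends. A solution chooses a colour at each vertex so that no edge receives a matched pair. Ordinary colouring and list colouring reduce to this problem.

**Theorem 1.** For every $q\ge3$ there is $g=g(q)$ such that every correspondence $q$-colouring problem on a graph of maximum degree at most $q\ln q+1$ and girth at least $g$ has a solution. Moreover, the colours can be prescribed arbitrarily on any set of vertices with pairwise distances at least $g$.

For small degrees the comparison with Kostochka's bound is as follows.

| Maximum degree | 4 | 6 | 9 | 11 | 14 |
|---|---|---|---|---|---|
| Colours in [16] | 4 | 5 | 6 | 7 | 9 |
| Colours in Theorem 1 | **3** | **4** | 5 | 6 | 7 |

The bold entries are optimal, by odd cycles and by Tashkinov's examples [21] respectively.

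A *factor of iid* on $T_d$ is a measurable, automorphism-equivariant function of independent uniform vertex labels.

**Theorem 2.** For $q\ge3$ and $d=\lfloor q\ln q\rfloor+1$, the tree $T_d$ has a factor of iid proper $q$-colouring. With respect to free generators, the Bernoulli shifts $[0,1]^{\mathbb F_2}$ and $[0,1]^{\mathbb F_3}$ have measurable chromatic numbers exactly 3 and 4.

**Theorem 3.** There is $\varepsilon>0$ such that every graph of maximum degree at most 3 and sufficiently large girth has $\chi_c\le3-\varepsilon$.

The proof of Theorem 1 has three steps.

1. An algorithm on $T_d$ that reads $L$ vertices and errs with probability much less than $L^{-2}$ gives an exact solution on every regular graph of large girth (Section 2). This holds for any local constraint.
2. Random greedy colouring with forced moves can be run on $T_d$ without errors, provided one polynomial inequality holds (Section 3). For $q=3$ the polynomial is a cubic.
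3. The error probability of a local simulation of this process can be squared while its cost grows only by a constant factor (Section 4).

The greedy process is a simplified version of those in [1, 20, 22]. We treat it as a recursive distributional equation, in the sense of Aldous and Bandyopadhyay [2]. Counting probes instead of radius comes from the theory of local computation algorithms [19, 7].

## 2. An exact transfer principle

Give each vertex of a $d$-regular graph an independent *label*, consisting of a uniform real in $[0,1]$ and a uniformly random ordering of its neighbours.

A *probe algorithm* started at $v$ first reads the label of $v$. It then repeatedly chooses a vertex already read and a number $j$, and reads the label of that vertex's $j$th neighbour. It also learns which edge leads back. Its choices and output are measurable functions of what it has seen. An *$L$-probe algorithm* makes at most $L$ reads.

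A *constraint of radius $r$* is an isomorphism-invariant condition on the outputs in a ball of radius $r$. Let $b$ be the number of vertices in such a ball of $T_d$.

**Theorem 4.** Suppose an $L$-probe algorithm with finitely many possible outputs is run from every vertex of $T_d$. Suppose the constraint fails at a given vertex with probability at most $1/(4b^2L^2)$. Then every $d$-regular graph of girth at least $2(L+r)$ has an assignment of outputs satisfying the constraint everywhere.

A hypothesis on the rate is necessary. The tree $T_2$ can be 2-coloured with $L$ probes and error $O(1/L)$, but odd cycles cannot be 2-coloured.

A *test* reads a nonempty random set $R$ of independent variables, one at a time and adaptively, and then passes or fails. We assume that $R$ has finitely many possible values.

**Lemma 5.** Consider finitely many tests, each reading at most $M$ variables. Suppose that for every variable $u$,
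$$\sum_{\text{tests}}\Pr(\text{the test reads }u\text{ and fails})\le\frac1{4M}.\tag{1}$$
Then all tests pass with positive probability.

*Proof.* For each test and each possible value $U$ of its read set, consider the bad event that it reads exactly $U$ and fails. Changing unread variables does not change a run, so this event is determined by the variables in $U$.

Fix a bad event $B$. By (1), the bad events sharing a variable with $B$, including $B$ itself, have total probability at most $1/4$. Put $x_B=2\Pr(B)\le1/2$. Then $x_B\prod(1-x_{B'})\ge\Pr(B)$, where the product is over the other bad events sharing a variable with $B$. This is the hypothesis of the general Lovász Local Lemma [10], so with positive probability no bad event occurs. ∎

**Lemma 6.** Consider an isomorphism-invariant test that reads at most $M$ labels, all within distance $\rho$ of its centre, and fails on $T_d$ with probability $p$. Run it at every vertex of a $d$-regular graph of girth greater than $2\rho+1$. Then the sum in (1) is at most $Mp$.

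*Proof.* Every ball of radius $\rho$ is isomorphic to a ball of $T_d$. By the symmetry of the tree, the probability that the test at $v$ reads $u$ and fails depends only on the distance from $u$ to $v$. Summing over $v$ with $u$ fixed therefore gives the same result as summing over $u$ with $v$ fixed. The latter sum is $\mathbb E[|R|\mathbf 1_{\rm fail}]\le Mp$. ∎

*Proof of Theorem 4.* The test at $v$ runs the algorithm from each vertex of the $r$-ball around $v$ and checks the constraint. Apply Lemmas 5 and 6 with $M=bL$ and $\rho=L+r-1$. Any finitely many constraints can then be satisfied simultaneously. Compactness handles infinite graphs. ∎

## 3. Exact greedy colouring of the tree

From now on fix $q\ge3$, $n=\lfloor q\ln q\rfloor$ and $d=n+1$. For Wormald's conjecture, $q=n=3$.

### 3.1 The subcriticality condition

A *trial* with parameter $x\in[0,1]$ produces a uniformly random colour from $[q]$ with probability $x$, and nothing otherwise. Let $p_{j,k}(x)$ be the probability that exactly $k$ colours are unused after $j$ independent trials. Put
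$$F(x)=\sum_{k\ge2}p_{n,k}(x).$$
Differentiating with respect to the parameter of each trial separately gives
$$F'(x)=-\frac{2n}{q}\,p_{n-1,2}(x).\tag{2}$$
In particular, $F(x)\ge F(1)>0$.

**Lemma 7.** The polynomial $D(x)=F(x)+(1-x)F'(x)$ is positive on $[0,1]$.

*Proof for $q=3$.* Here
$$F(x)=3\left(1-\tfrac23x\right)^3-2(1-x)^3=1-2x^2+\tfrac{10}9x^3.$$
So $D'(x)=(1-x)\left(\frac{20}3x-4\right)$, and the minimum of $D$ is $D(3/5)=1/25$. ∎

The case $q\ge4$ is proved in Section 7.

By Lemma 7, the function $A(t)=(1-t)/F(t)$ has derivative $-D/F^2<0$ and decreases from 1 to 0 on $[0,1]$. The lemma also gives
$$\lambda:=\max_{0\le t\le1}\bigl(-A(t)F'(t)\bigr)<1.\tag{3}$$

Use the real label of each vertex to generate an *alarm time* $\sigma$ with $\Pr(\sigma>t)=A(t)$, and an independent uniformly random *preference order* on $[q]$. Informally, a vertex takes its favourite available colour when its alarm rings, or earlier if only one colour remains available. We now construct this process.

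### 3.2 Messages

A *message* is a pair $(\tau,c)\in(0,1]\times[q]$, meaning that colour $c$ arrives at time $\tau$. We also allow the empty message $\varnothing$, which never arrives.

Given the label of a vertex and finitely many input messages $(\tau_i,c_i)$, put
$$\Lambda(t)=[q]\setminus\{c_i:\tau_i\le t\},\qquad \tau=\min\bigl(\sigma,\ \inf\{t:|\Lambda(t)|\le1\}\bigr).$$
The rule $\Phi$ returns $(\tau,c)$, where $c$ is the favourite colour in $\Lambda(\tau)$. If simultaneous arrivals make this list empty, take the favourite colour in $[q]$. We say that the vertex *stops* at time $\tau$.

Let $\nu$ be the uniform distribution on $(0,1]\times[q]$. With $n$ independent inputs of law $\nu$,
$$\Pr(\tau>t)=A(t)F(t)=1-t.$$
By symmetry of the colours, **the output again has law $\nu$**.

Fix a large integer $K$. Put $\delta=1/K$ and $I_k=((k-1)\delta,k\delta]$. We call $I_k\times\{c\}$ the *cell* $(k,c)$, and say that it belongs to *slice* $k$. For a message $X$, let $X[k,c]=X$ if $X$ lies in this cell, and $X[k,c]=\varnothing$ otherwise. Two messages *agree on* a cell if these values coincide. Note that $\Phi[k,c]$ depends on the inputs only through their values on cells of slices at most $k$.

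Fix a cell $(k,c)$ and inputs $X_1,\dots,X_n$. Define $J_i\subseteq[q]$, using only the label and the inputs $X_j$ with $j\ne i$, as follows.

* If $\sigma\in I_k$, or one of these inputs arrives in $I_k$, put $J_i=[q]$.
* Otherwise, if $\sigma>k\delta$ and these inputs leave exactly a two-element list $\{c,c'\}$ at time $(k-1)\delta$, put $J_i=\{c'\}$.
* In all other cases put $J_i=\emptyset$.

Let $\mathcal C_i$ consist of all cells of slices less than $k$, together with the cells $(k,c')$ for $c'\in J_i$.

**Lemma 8.**

(a) With the label and the other inputs fixed, $\Phi[k,c]$ depends on $X_i$ only through its values on $\mathcal C_i$.

(b) If the inputs are independent with law $\nu$, then for each fixed integer $s\ge1$, uniformly in $(k,c)$,
$$\sum_{i=1}^n\mathbb E|J_i|^s\le\lambda+O(\delta).$$

*Proof.* Part (a) is clear in the first case of the definition. Outside that case, only the arrival of $X_i$ can make the vertex stop in $I_k$. It stops there with colour $c$ exactly when $\sigma>k\delta$, the other inputs leave a two-element list $\{c,c'\}$, and $X_i$ lies in cell $(k,c')$. The stopping time is then the arrival time of $X_i$. This proves (a).

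The first case has probability $O(\delta)$, because $\sigma$ has bounded density. With $t=(k-1)\delta$, the second has probability at most $A(t)\,p_{n-1,2}(t)\cdot2/q$. Part (b) now follows from (2) and (3). ∎

### 3.3 Construction of the colouring

For a directed edge $u\to v$ of $T_d$, its *branch* is the component of $u$ in $T_d-uv$.

**Lemma 9.** There are equivariantly defined messages $X_{u\to v}$, each of law $\nu$ and determined by the alarms and preferences in its branch, such that almost surely
$$X_{u\to v}=\Phi\bigl(\text{label of }u;\ (X_{w\to u})_{w\sim u,\,w\ne v}\bigr).\tag{4}$$
They commute with permutations of the colours.

*Proof.* Let $X^0_{u\to v}$ have time $1-A(\sigma_u)$ and the favourite colour of $u$. Define $X^{h+1}$ by inserting $X^h$ in the right side of (4). All these messages have law $\nu$, and messages from disjoint branches are independent. Put
$$e_k(h)=\max_c\Pr\bigl(X^h[k,c]\ne X^{h+1}[k,c]\bigr).$$

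Suppose that $X^{h+1}$ and $X^{h+2}$ disagree on $(k,c)$ at some edge. Compare their inputs $X_i^h$ and $X_i^{h+1}$. By Lemma 8(a), one of the following occurs.

* Some input pair disagrees in a slice less than $k$.
* At least two input pairs disagree in slice $k$.
* Some pair $i$ disagrees on a cell $(k,c')$ with $c'\in J_i$, where $J_i$ is computed from $(X_j^h)_{j\ne i}$.

A given pair disagrees in slice $k$ with probability at most $\min(2\delta,qe_k(h))$. Also, $J_i$ is independent of branch $i$. Hence
$$e_k(h+1)\le nq\sum_{l<k}e_l(h)+\bigl(n^2q\delta+\lambda+O(\delta)\bigr)e_k(h).$$
For small $\delta$ the last coefficient is less than 1. Induction on $k$ then gives $\sum_he_k(h)<\infty$. By Borel–Cantelli, every sequence $X^h_{u\to v}$ is almost surely eventually constant. The limits have the required properties. ∎

Let $\varphi(v)$ be the colour obtained by applying $\Phi$ at $v$ to all $d$ incoming messages. These messages are independent, so their times are almost surely distinct and the list at the stopping time is nonempty.

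*Proof of Theorem 2.* We first show that $\varphi$ is proper. For an edge $uv$, the messages $X_{u\to v}$ and $X_{v\to u}$ are independent, so their times almost surely differ. Say $X_{u\to v}=(t,c)$ is the earlier one.

Adding the input $X_{v\to u}$ at $u$ changes nothing up to time $t$, so $\varphi(u)=c$. Before time $t$, the vertex $v$ behaves as in the computation of $X_{v\to u}$, so it does not stop. From time $t$ onwards its list excludes $c$. Thus $\varphi(v)\ne c$.

The Cayley graphs of $\mathbb F_2$ and $\mathbb F_3$ are $T_4$ and $T_6$, so $q=3$ and $q=4$ give the stated upper bounds.

For the lower bounds we use Bowen's entropy inequality [6] (see also [3]). It says that every finite-valued factor $Z$ of a Bernoulli shift of $\mathbb F_r=\langle s_1,\dots,s_r\rangle$ satisfies
$$\sum_{i=1}^r H(Z_e,Z_{s_i})\ge(2r-1)H(Z_e).$$
Equivalently, $H(Z_e)\ge\sum_iI(Z_e;Z_{s_i})$. For a proper $k$-colouring, the law of $(Z_e,Z_{s_i})$ is supported off the diagonal. That set has measure at most $1-1/k$ under the product of the marginals, so $I(Z_e;Z_{s_i})\ge\ln\frac k{k-1}$. Therefore $k\ge\bigl(\frac k{k-1}\bigr)^r$, which fails for $(r,k)=(2,2)$ and $(3,3)$. ∎

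## 4. Computing the colouring with few probes

Computing $X^h$ directly takes about $n^h$ reads, and the error bound above decays too slowly for Theorem 4. We need a faster method.

An *estimator* is a probe algorithm with a bounded number of reads that takes a directed edge, reads only in its branch, and returns a message $Y$. Its *error* is $\Pr(Y\ne X)$. Its *cost* $W$ is the random number of reads, counted with repetition. We write $\|W\|_s=(\mathbb EW^s)^{1/s}$.

**Lemma 10 (error squaring).** For each integer $s\ge1$ there are $\eta_0>0$ and an integer $C\ge2$ with the following property. If an estimator has error at most $\eta\in(0,\eta_0]$ and $\|W\|_s\le w$, where $w\ge1$, then some estimator has error at most $C\eta^2$ and $\|W\|_s\le Cw$.

*Proof.* We define a procedure $\mathrm{Ask}_h(u\to v;k,c)$ that guesses $X_{u\to v}[k,c]$. The procedure $\mathrm{Ask}_0$ returns $\varnothing$ without reading anything. The procedure $\mathrm{Ask}_{h+1}$ works as follows.

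1. Read the label of $u$, and let $u_1,\dots,u_n$ be its neighbours other than $v$. Run the given estimator on each $u_i\to u$, obtaining $Y_i$.
2. Compute $J_i$ and $\mathcal C_i$ from $(Y_j)_{j\ne i}$. Call $\mathrm{Ask}_h$ on $u_i\to u$ for every cell of $\mathcal C_i$.
3. If $Y_i$ agrees with all the answers from branch $i$, put $\widetilde Y_i=Y_i$. Otherwise let $\widetilde Y_i$ be the first nonempty answer from that branch, or $\varnothing$ if there is none.
4. Return $\Phi(\text{label of }u;\widetilde Y_1,\dots,\widetilde Y_n)[k,c]$.

The set $J_i$ is independent of branch $i$. It equals the set computed from the true messages except with probability at most $n\eta$. By Lemma 8(b), we can fix $\delta$, $\eta_0$ and $\theta<1$, depending only on $q$ and $s$, such that
$$\sum_i\mathbb E|J_i|^j\le\theta\qquad(1\le j\le s).\tag{5}$$
All implied constants below depend only on $q$ and $s$.

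*Error.* Suppose that all answers in step 2 are correct and that at most one guess in step 1 is wrong. Choose $i$ so that $Y_j=X_{u_j\to u}$ for all $j\ne i$. Then $\widetilde Y_j=X_{u_j\to u}$ for these $j$, and $\mathcal C_i$ was computed from the true messages. Moreover, $\widetilde Y_i$ agrees with $X_{u_i\to u}$ on $\mathcal C_i$. By Lemma 8(a), the returned value is correct.

Let $\epsilon_k(h)$ be the maximum over $c$ of the error probability of $\mathrm{Ask}_h(\cdot\,;k,c)$. The guesses in different branches err independently. Using also (5) and the independence of $J_i$ from branch $i$, we obtain
$$\epsilon_k(h+1)\le n^2\eta^2+nq\sum_{l<k}\epsilon_l(h)+\theta\,\epsilon_k(h).$$
Induction on $k$ gives
$$\limsup_{h\to\infty}\epsilon_k(h)=O(\eta^2).\tag{6}$$

*Cost.* For $1\le j\le s$, let $m_{k,j}(h)$ be the maximum over $c$ of the $L^j$ norm of the cost of $\mathrm{Ask}_h(\cdot\,;k,c)$. Put $m_{k,0}(h)=0$.

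Let $V_{i,c'}$ be the cost that $\mathrm{Ask}_h(u_i\to u;k,c')$ would incur if called. The calls for slice $k$ in step 2 cost $\sum_iZ_i$, where $Z_i=\sum_{c'\in J_i}V_{i,c'}$. Conditioning on $J_i$ and using Minkowski's inequality and (5),
$$\sum_i\mathbb EZ_i^j\le\theta\,m_{k,j}(h)^j.$$

Every other term in the expansion of $(\sum_iZ_i)^j$ has all exponents at most $j-1$. We have $Z_i\le\sum_{c'\in[q]}V_{i,c'}$, and these upper bounds are independent for different $i$. So each such term has expectation at most $(q\,m_{k,j-1}(h))^j$, and there are at most $n^j$ of them. Adding the costs of step 1 and of the earlier slices gives
$$m_{k,j}(h+1)\le1+nw+nq\sum_{l<k}m_{l,j}(h)+nq\,m_{k,j-1}(h)+\theta^{1/j}m_{k,j}(h).$$
Since $m_{k,j}(0)=0$ and $\theta<1$, induction on $k+j$ yields
$$\sup_hm_{k,j}(h)=O(w).\tag{7}$$

Now fix a sufficiently large finite $h$. The new estimator calls $\mathrm{Ask}_h$ for all $Kq$ cells and returns the first nonempty answer, or $\varnothing$ if there is none. The lemma follows from (6) and (7). ∎

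**Proposition 11.** For every integer $a\ge1$ there are arbitrarily large $L$ for which some $L$-probe algorithm started at $v$ returns $\varphi(v)$ with probability at least $1-L^{-a}$. The algorithm can be chosen to commute with permutations of the colours.

*Proof.* Apply Lemma 10 with $s=a+1$. By the proof of Lemma 9, some $X^h$ is an estimator with error at most $\min(\eta_0,1/(2C))$ and bounded cost. After $m$ applications of Lemma 10, we have an estimator with error at most $2^{-2^m}$ and $\|W\|_s=O(C^m)$.

Run this estimator on the $d$ edges into $v$ and apply $\Phi$. If more than $L=C^{(s+1)m}$ reads would be needed, stop and return an arbitrary colour. By Markov's inequality, the error probability $p$ satisfies
$$L^ap\le dL^a2^{-2^m}+O\bigl(C^{sm}/L\bigr)\longrightarrow0\qquad(m\to\infty).$$

To make the algorithm symmetric, first rename the colours so that the preference order of $v$ is $1,\dots,q$. Run the algorithm and undo the renaming. Since $\varphi$ commutes with renaming, the new error probability is the old one conditioned on one preference order at $v$. It is therefore at most $q!\,p\le L^{-a}$ for large $m$. ∎

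Proposition 11 with $q=a=3$, together with Theorem 4, already proves Wormald's conjecture.

## 5. Proof of Theorem 1

Take the algorithm of Proposition 11 with $a=5$ and $L$ large, and put $g=4L+1$. By compactness we may assume that the graph $G$ is finite. Attach infinite trees to make it $d$-regular, with arbitrary palettes and bijections on the new parts. This changes neither the girth nor the distances within $G$. Let $P$ be the set of precoloured vertices.

Give each vertex a random label, with its preference order on its own palette. Every ball of radius $L$ is a tree. Within such a ball, the edge bijections identify all palettes with $[q]$, and the problem becomes ordinary colouring. This identification is unique up to one permutation of $[q]$. By symmetry of the algorithm, it has a well-defined run from each vertex $v$ and returns a colour in the palette of $v$.

For $z\in P$, let $E_z$ be the event that $\sigma_z\le L^{-2}$ and the favourite colour of $z$ is the prescribed one. Since $A'$ is bounded away from 0, we have $\pi:=\Pr(E_z)=\Omega(L^{-2})$. Condition on all the events $E_z$. The labels remain independent. We use two kinds of test.

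* For $v\in V(G)$, run the algorithm from $v$ and its neighbours, and check the edges at $v$.
* For $z\in P$, run the algorithm from $z$, and check that it returns the prescribed colour.

Each test reads at most $M=(d+1)L$ labels, all within distance $L$ of its centre. Fix a vertex $u$. The tests that can read $u$ depend only on the ball of radius $2L$ around $u$, and this ball contains at most one vertex of $P$.

Without conditioning, a test of the first kind fails with probability at most $(d+1)L^{-5}$. Conditioning increases the relevant probabilities by a factor of at most $\pi^{-1}$. By Lemma 6, these tests contribute at most $\pi^{-1}(d+1)^2L^{-4}$ to the sum in (1).

At most one test of the second kind can read $u$. On $T_d$, given $E_z$, the colour $\varphi(z)$ is the prescribed one unless an incoming message arrives by time $L^{-2}$. The incoming messages are independent of the label of $z$. So this test fails with probability at most $dL^{-2}+\pi^{-1}L^{-5}$.

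The sum in (1) is thus $O(L^{-2})$, which is less than $1/(4M)$ for large $L$. By Lemma 5, some choice of labels passes every test. The outputs form the required colouring. ∎

## 6. Proof of Theorem 3

Recall that $\chi_c(H)\le r$ if the vertices of $H$ can be placed on a circle of circumference $r$ with adjacent vertices at distance at least 1. By compactness we may take $H$ finite. Colourings of blocks can be combined by rotation, so we may assume that $H$ is 2-connected.

Put $g_0=g(3)$, $\rho=2g_0+2$ and $\ell=2^{\rho+4}$. Assume that $H$ has girth at least $4\ell$.

**Step 1: cut $H$ into short paths.** Take two copies of $H$ and join each vertex of degree 2 to its twin. The result is cubic and has at most one bridge. By Petersen's theorem, a cubic graph with at most two bridges has a perfect matching. Restricting one to $H$ gives a matching $M$ such that $H-M$ has maximum degree at most 2.

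Choose a maximal family of vertex-disjoint paths with $\ell$ edges in $H-M$. Haxell's theorem [13] says that if a graph of maximum degree at most $\Delta$ is partitioned into vertex classes of size at least $2\Delta$, then some independent set meets every class. Each edge of $H$ is within distance $\rho$ of at most $\ell/2$ other edges. We can therefore choose one edge from each path so that the chosen edges have pairwise distances greater than $\rho$. Call this set $Q$.

Call the components of $H-M-Q$ *segments*. By maximality, every cycle of $H-M$ contains a path of the family. So does every path with $3\ell$ edges in $H-M$, because its middle third must meet one. Hence each segment is a path with at most $3\ell$ vertices.

By the girth assumption, every edge of $M\cup Q$ joins two different segments. A segment is adjacent to at most $9\ell$ others. Give the segments ranks in $\{1,\dots,9\ell+1\}$ so that adjacent segments have different ranks. Orient the edges of $M\cup Q$ from lower to higher rank.

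**Step 2: realise this orientation by a 3-colouring.** We claim that $H$ has a proper colouring $f:V(H)\to\mathbb Z_3$ with $f(v)=f(u)+1$ for every oriented edge $u\to v$ of $M\cup Q$.

A component of $M\cup Q$ that contains an edge of $Q$ is a path with at most three edges. Precolour each such path in accordance with its orientation, and delete its edges. After the deletion, the precoloured vertices have pairwise distances at least $\rho-2$. For vertices of different paths this follows from the choice of $Q$, and for vertices of the same path it follows from the girth.

Contract each remaining edge of $M$, giving the new vertex the palette $\{(i,i+1):i\in\mathbb Z_3\}$. Each uncontracted edge forbids the pairs in a bijection between two palettes. The resulting graph has maximum degree at most 4. Its girth, and the distances between its precoloured vertices, are at least $g_0$. Theorem 1 proves the claim.

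**Step 3: perturb the colouring.** This step is the standard height-function argument, which goes back to Minty. Orient every edge of $H$ as $u\to v$ when $f(v)=f(u)+1$. A directed walk can leave a segment only for one of higher rank. So the orientation is acyclic, and every directed path has at most $B=3\ell(9\ell+1)$ vertices.

Let $h(v)$ be the length of a longest directed path ending at $v$, and put
$$\psi(v)=f(v)+h(v)/B\in\mathbb R/3\mathbb Z.$$
For an edge $u\to v$ we have $1\le h(v)-h(u)\le B-1$. Hence $\psi(v)-\psi(u)\in[1+1/B,\ 2-1/B]$, so adjacent vertices are at circular distance at least $1+1/B$. Rescaling gives $\chi_c(H)\le3B/(B+1)$. ∎

## 7. Proof of Lemma 7 for $q\ge4$

Put $N=n-2$, $y=x/q$ and $r_k=p_{N,k}(x)$. We have $D(0)=1$, $D(1)=F(1)>0$ and $D'=(1-x)F''$. Differentiating (2) shows that $F''$ is a nonzero constant multiple of $3r_3-2r_2$. It therefore suffices to prove $D(x)>0$ at points $x\in(0,1)$ where $3r_3=2r_2$.

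At such a point, $p_{n-1,2}=(1-2y)r_2+3yr_3=r_2$. This is positive, since $N\ge q-2$. Also
$$F=\sum_{k\ge2}r_k-2yr_2-2y\,p_{n-1,2}\ge\left(\tfrac53-4y\right)r_2.$$
By (2),
$$D(x)\ge\frac{2Nr_2}{q}(x-x_0),\qquad\text{where }x_0=\frac{n-5q/6}{N}<1.$$
So it is enough to show that
$$3r_3>2r_2\qquad\text{for }0<x\le x_0.\tag{8}$$

**The cases $q=4,5$.** Put $z=(1-x)/y$, and let $\nabla f(z)=f(z+1)-f(z)$. Inclusion–exclusion gives $r_k=\binom qky^N\nabla^{q-k}z^N$. Thus $3r_3-2r_2$ has the sign of $\bigl((q-2)\nabla^{q-3}-2\nabla^{q-2}\bigr)z^N$.

* For $q=4$ this is $6z^2-6z-10$, and $x\le x_0$ means $z\ge16/5$.
* For $q=5$ it is $90z^4+120z^3-450z^2-1260z-894$, and $x\le x_0$ means $z\ge65/23$.

Each polynomial has exactly one positive root by Descartes' rule, and each is positive at $z=2.8$. This proves (8) in both cases.

**The case $q\ge6$.** Condition on two specified colours being unused in the $N$ trials, and let $U$ count the other unused colours. Then $3r_3/r_2=\Pr(U=1)/\Pr(U=0)$. The conditioned trials are independent, and each produces a given remaining colour with probability $\gamma=y/(1-2y)$.

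We use the classical fact that such occupancy counts have real-rooted generating functions. Indeed, the generating function of $U$ arises from $z^{q-2}$ by applying $N$ times the map
$$f\mapsto f+\gamma(1-z)f'=\gamma(1-z)^{1+1/\gamma}\bigl((1-z)^{-1/\gamma}f\bigr)'.$$
If a probability generating polynomial $f$ has only real roots, Rolle's theorem on $(-\infty,1)$ gives its image at least $\deg f-1$ real roots. The image has degree at most $\deg f$, so all its roots are real.

Hence $U$ is distributed as a sum of independent Bernoulli variables with parameters $b_i<1$. By Cauchy–Schwarz,
$$\frac{\Pr(U=1)}{\Pr(U=0)}=\sum_i\frac{b_i}{1-b_i}\ge\frac{(\mathbb EU)^2}{\operatorname{Var}U}.$$
Put $\alpha=\frac{1-3y}{1-2y}$ and $\beta=\frac{1-4y}{1-3y}$. Then $\mathbb EU=(q-2)\alpha^N$ and $\mathbb E[U(U-1)]=(q-3)\beta^N\,\mathbb EU$. So (8) follows if
$$\Gamma(y):=3(q-2)\alpha^N-2(q-3)\beta^N>2\qquad\text{for }0<y\le y_0:=x_0/q.$$

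On $[0,1/8]$ we have $\alpha\ge\beta>0$ and $\alpha^2>2/3$, so
$$\Gamma'(y)=-\frac{N}{(1-3y)^2}\left(3(q-2)\alpha^{N+1}-2(q-3)\beta^{N-1}\right)<0.$$
It remains to find one $y\in[y_0,1/8]$ with $\Gamma(y)>2$. For $6\le q\le14$, substituting $y_0$ gives the following.

| $q$ | 6 | 7 | 8 | 9 | 10 | 11 | 12 | 13 | 14 |
|---|---|---|---|---|---|---|---|---|---|
| $N$ | 8 | 11 | 14 | 17 | 21 | 24 | 27 | 31 | 34 |
| $y_0$ | $\frac5{48}$ | $\frac{43}{462}$ | $\frac1{12}$ | $\frac{23}{306}$ | $\frac{22}{315}$ | $\frac{101}{1584}$ | $\frac{19}{324}$ | $\frac{133}{2418}$ | $\frac{73}{1428}$ |
| $\Gamma(y_0)>$ | 2.26 | 2.19 | 2.19 | 2.23 | 2.04 | 2.13 | 2.23 | 2.14 | 2.25 |

For $q\ge15$, put $a=\ln q-5/6$ and $y=a/N\ge y_0$. Since $N\ge q\ln q-3\ge q(a+0.6)$, we have $y\le1/15$ and
$$ay\le\frac{a^2}{q(a+0.6)}<0.095.$$
Here the middle expression is decreasing for $q\ge15$, so it suffices to evaluate it at $q=15$. It follows that $w:=2.5\,ay/(1-3y)<0.3$. Now
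$$-N\ln\alpha=a+N\int_{2y}^{3y}\frac{t\,dt}{1-t}\le a+w,\qquad -N\ln\beta=a+N\int_{3y}^{4y}\frac{t\,dt}{1-t}\ge a+1.4w.$$
Therefore
$$\Gamma(y)\ge e^{5/6}\left[\left(3-\tfrac6q\right)e^{-w}-\left(2-\tfrac6q\right)e^{-1.4w}\right]\ge e^{5/6}\left[2.6e^{-w}-1.6e^{-1.4w}\right].$$
The last expression decreases for $w\ge0$ and exceeds $2.01$ at $w=0.3$. This proves (8), and with it Lemma 7. ∎

## 8. Remaining questions

The girth required by our proof is very large, and we have not tried to optimise it. For maximum degree 5, the optimal number of colours at large girth is 3 or 4. This is now the only degree for which 3-colourability at large girth is undecided. The $\varepsilon$ in Theorem 3 is tiny, and we do not settle the Pentagon conjecture. By Theorem 4, that conjecture would follow from $L$-probe algorithms for $C_5$-colouring $T_3$ with error $o(L^{-2})$. Connections between local algorithms and measurable colourings of general Borel graphs are developed in [5]. We do not know whether Theorem 2 extends to all free measure-preserving actions of $\mathbb F_2$.
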